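# A Polynomial Improvement over Bellman's Algorithm for Knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellman's dynamic program solves 0-1 Knapsack with $n$ items and capacity $t$ in time $O(nt)$. A polynomially faster algorithm was known only when $t$ is not much larger than $n$. For $t=n^2$, the best known saving was a factor of about $\log\log n$. We prove that for every $\delta>0$ there is an $\varepsilon>0$ such that Knapsack can be solved, for all capacities up to $t$ at once, in randomized time $\widetilde O(nt^{1-\varepsilon}+t^{1+\delta})$. Thus Bellman's algorithm can be beaten by a polynomial factor whenever $n$ and $t$ are polynomially related. The main new ingredient is a structure theorem: for polynomially bounded weights and arbitrary profits, the optimal solutions for all target weights lie in a few small Hamming balls.

## 1. Introduction

In 0-1 Knapsack we are given $n$ items with positive integer weights $w_i$ and integer profits $p_i$, and a capacity $t$. We seek a set of maximum profit with total weight at most $t$. Bellman [3] solved the problem in time $O(nt)$ in 1957. Axiotis and Tzamos [2] asked whether the multiplicative dependence on the capacity is necessary: must every item cost a full pass over a table of length $t$?

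### 1.1 Previous results

Most progress has required another parameter to be small. The known bounds include:

- $\widetilde O(n+Dt)$ for $D$ distinct weights, by Axiotis and Tzamos [2] (see also [14]);
- $\widetilde O(n^{3/2}w_{\max})$, by He and Xu [11];
- $\widetilde O(n+w_{\max}^2)$, by Bringmann [6] and Jin [13];
- $\widetilde O(n+t\sqrt{p_{\max}})$, by Bringmann, Dürr and Polak [7].

For $t=\Theta(n)$, Knapsack is equivalent to $(\min,+)$-convolution under subquadratic reductions [9, 15]. The recent truly subquadratic algorithm for that problem, presented by Alman and Vassilevska Williams [1], therefore gives time $\widetilde O(n+t^{2-\mu})$ for a small constant $\mu>0$. Zhou [19] strengthened this to $\widetilde O(n+\min(w_{\max},p_{\max})^{1.961})$. In the worst case, these bounds beat $nt$ only for $t$ up to about $n^{1.04}$.

For larger $t$, the best general bound is due to Seddighin and Seddighin [18]:
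$$O\!\left(n+nt\,\frac{\log\log\log n}{\log\log n}\right).$$

### 1.2 New results

The notation $\widetilde O$ hides factors polylogarithmic in $n$ and in the input numbers. Our algorithms are randomized and correct with high probability.

**Theorem 1.** *For every $\delta>0$ there is an $\varepsilon>0$ such that 0-1 Knapsack can be solved in time*
$$\widetilde O\big(n\,t^{1-\varepsilon}+t^{1+\delta}\big).$$
*The algorithm returns the optimal value for every capacity $0,\dots,t$, and an optimal set for any one prescribed capacity. For every integer $k\ge1$, one can take $\delta=5/k$ and $\varepsilon=2^{-50k}$.*

**Corollary 2.** *For every $C\ge1$ there is an $\varepsilon>0$ such that the following hold for polynomially bounded profits.*

1. *If $t\le n^C$, then 0-1, Bounded and Unbounded Knapsack can be solved in time $\widetilde O(n+n^{1-\varepsilon}t)$.*
2. *If $w_{\max}\le n^C$, then 0-1 Knapsack can be solved in time $\widetilde O(n^{3/2-\varepsilon}w_{\max})$.*

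The second part improves the bound of He and Xu by a polynomial factor. Two other textbook dynamic programs can be accelerated as well.

**Corollary 3.** *For every $\delta>0$ there is an $\varepsilon>0$ such that time $\widetilde O(nT^{1-\varepsilon}+T^{1+\delta})$ suffices for:*

1. *0-1 Knapsack, with $T=\mathrm{OPT}+1$;*
2. *0-1 Knapsack with a fixed number $r$ of constraints and capacities $t_1,\dots,t_r$, with $T=\prod_j(t_j+1)$.*

The exponents are very small, and we have not optimized them. In Corollary 2, $\varepsilon$ depends on $C$. We claim no improvement when $t$ is superpolynomial in $n$.

### 1.3 Overview

The unbalanced 3SUM technique of Chan, Itakura, Ma and Yu [8] gives a polynomial saving for one basic operation: update a table by adding *at most one* item from a large batch. Combined with color coding as in [5], this handles solutions with few items.

The difficulty is that a solution may use a constant fraction of every batch. The usual proximity bound, which places an optimum within $O(w_{\max})$ items of the greedy solution, says nothing when $w_{\max}>n$. We use two new ideas.

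**Each table entry predicts its own future.** A block of light items has small total weight, so we can afford to list all of its optimal subsets. The choices that a table entry makes on a random sample of the block then identify, up to a few errors, the choices it should make on the rest. After color coding, it suffices to correct at most one error per batch.

**The predictions form few clusters.** Correcting item $i$ means adding it for some entries and removing it for others, so the update is not a convolution. We prove that the optimal subsets form few Hamming clusters (Theorem 5). Within a cluster, the update is a convolution except on a sparse set of pairs, which we handle directly.

## 2. Preliminaries

Let $U\ge\max(2,nt)$ bound the absolute values of all input numbers. We work on a word RAM, and all intermediate integers have $O(\log U)$ bits. Constants, including the exponent of $\log U$ hidden in $\widetilde O$, may depend on fixed parameters such as $\delta$.

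"With high probability" (w.h.p.) means with probability at least $1-U^{-c}$, for any desired constant $c$. We may therefore take union bounds over $U^{O(1)}$ events. An execution that exceeds its time bound is aborted.

For a set $Z$ of items, $w(Z)$ and $p(Z)$ denote its total weight and profit. The *distance* between two sets is the size of their symmetric difference $Z\triangle Z'$.

A *table* is a function $f:\{0,\dots,t\}\to\mathbb Z\cup\{-\infty\}$, extended by $-\infty$ to negative arguments. For a set $I$ of items, define
$$(f\oplus I)(y)=\max_{Z\subseteq I}\big(f(y-w(Z))+p(Z)\big),\qquad 0\le y\le t.$$
For disjoint $I$ and $J$ we have $(f\oplus I)\oplus J=f\oplus(I\cup J)$. Bellman's algorithm computes $f\oplus I$ in time $O(t)$ per item.

We prove the bound of Theorem 1 for computing $f\oplus I$, with an arbitrary table $f$ and profits of either sign. To solve Knapsack, start with $f(0)=0$ and $f(x)=-\infty$ for $x>0$, and take prefix maxima at the end.

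Besides the Chernoff and Hoeffding bounds [12], we use two standard facts.

- **Sauer–Shelah lemma** [17]. A family *shatters* a set $X$ if every subset of $X$ is the intersection of $X$ with some member. A family on at most $s$ points that shatters no $d$-element set has at most $\sum_{i<d}\binom si\le(s+1)^{d-1}$ members.
- **Isolation lemma** [16]. Give each of $L$ points an independent uniform value in $\{1,\dots,\Gamma\}$. Any fixed nonempty family of subsets has a unique member of maximum total value with probability at least $1-L/\Gamma$.

## 3. Optimal solutions form few clusters

Fix a set $I$ of items. Call $Z\subseteq I$ *canonical* if it has strictly larger profit than every other subset of $I$ of the same weight.

**Lemma 4.** *Let $Z,Z'$ be canonical. If $X\subseteq Z\setminus Z'$ and $X'\subseteq Z'\setminus Z$ satisfy $w(X)=w(X')$, then $X=X'=\emptyset$.*

*Proof.* Otherwise $(Z\setminus X)\cup X'$ differs from $Z$ and has the same weight, so $p(X')<p(X)$. By symmetry $p(X)<p(X')$, a contradiction. ∎

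**Theorem 5 (clustering).** *Fix an integer $d\ge2$, let $L$ be sufficiently large in terms of $d$, and put*
$$M=\big\lfloor L^{2^{-d-2}}\big\rfloor,\qquad \rho=M^{-1/d}.$$
*If $|I|\le L$ and $w(I)\le L^{d/2}$, then there are no $M$ canonical subsets of $I$ with pairwise distances greater than $\rho L$.*

*Proof.* Suppose $Z_1,\dots,Z_M$ are such sets. We construct an exchange forbidden by Lemma 4.

*Many disjoint sets are shattered.* Let $J\subseteq I$ with $|J|\le\rho L/2$. Any two of the $Z_a$ differ on more than $\rho L/2$ items of $I\setminus J$. Sample $s=\lceil4\rho^{-1}\ln M\rceil$ items of $I\setminus J$ independently and uniformly. A given pair of sets agrees on the sample with probability at most $(1-\rho/2)^s\le M^{-2}$. Hence there is a set of at most $s$ items of $I\setminus J$ on which all $M$ sets are distinct. For large $L$,
$$(s+1)^{d-1}=O\big(M^{1-1/d}\log^{d-1}M\big)<M.$$
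By the Sauer–Shelah lemma, $Z_1,\dots,Z_M$ shatter a $d$-element subset of $I\setminus J$. Applying this repeatedly gives at least $\rho L/(2d)$ pairwise disjoint shattered $d$-element sets.

*Many are shattered in the same way.* Write each of these sets as a tuple $(e_1,\dots,e_d)$. Choose for it a *signature* $\varphi:2^{[d]}\to[M]$ such that, for all $N\subseteq[d]$ and $j\in[d]$,
$$e_j\in Z_{\varphi(N)}\iff j\in N.$$
There are at most $M^{2^d}\le L^{1/4}$ signatures, and $\rho\ge L^{-1/16}$. So some signature $\varphi$ is shared by
$$r\ge\frac{\rho L^{3/4}}{2d}\ge\sqrt L$$
tuples. Denote them by $(e_{u,1},\dots,e_{u,d})$ for $u=1,\dots,r$.

*Two sums collide.* For $a\in\{0,\dots,r\}^d$, let
$$W(a)=\sum_{j=1}^d\sum_{u=1}^{a_j}w_{e_{u,j}}.$$
Each $W(a)$ is an integer in $[0,L^{d/2}]$. Since $(r+1)^d>L^{d/2}+1$, there are $a\ne b$ with $W(a)=W(b)$. Put
$$X=\{e_{u,j}:b_j<u\le a_j\},\qquad X'=\{e_{u,j}:a_j<u\le b_j\}.$$
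These sets have equal weight and are not both empty.

Let $N=\{j:a_j>b_j\}$, $Z=Z_{\varphi(N)}$ and $Z'=Z_{\varphi([d]\setminus N)}$. All $r$ tuples have signature $\varphi$, so $X\subseteq Z\setminus Z'$ and $X'\subseteq Z'\setminus Z$. This contradicts Lemma 4. ∎

## 4. Convolution with forbidden pairs

Fix an integer $\ell\ge1$ and put $\eta=1/(32\,\ell\,4^\ell)$. We need a counting version of the unbalanced 3SUM algorithm of [8]. It is proved in Section 6.

**Lemma 6 (counting).** *Let $A,B$ be multisets and $Y$ a set, each consisting of $O(t)$ integers of absolute value $U^{O(1)}$. W.h.p., in time*
$$\widetilde O\big(|A||B|\,t^{-\eta}+t^{1+5/\ell}\big),$$
*one can compute for every $y\in Y$ the number of pairs $(a,b)\in A\times B$ with $a+b=y$.*

Exact counts let us exclude prescribed pairs from a $(\max,+)$-convolution.

**Lemma 7.** *Suppose we are given $N$ sources $(x_j,a_j)$, $K$ moves $(u_i,b_i)$, and a set $E$ of forbidden index pairs $(j,i)$. Assume that $N,K=O(t)$ and that all numbers are integers of absolute value $U^{O(1)}$. W.h.p., in time*
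$$\widetilde O\big(NK\,t^{-\eta}+|E|+t^{1+5/\ell}\big),$$
*one can find for every $y\in\{0,\dots,t\}$ a pair $(j,i)\notin E$ that maximizes $a_j+b_i$ subject to $x_j+u_i=y$, or report that none exists.*

*Proof.* Add constants to make all $a_j$ and $b_i$ nonnegative. Indexing from zero, replace $a_j$ by $NKa_j+Kj$ and $b_i$ by $NKb_i+i$. The maximum value now identifies a maximizing pair, so it suffices to compute values.

Let $\Omega$ be a power of two greater than every $a_j+b_i+2$. Define
$$v_s(y)=\max\big\{\lfloor a_j/2^s\rfloor+\lfloor b_i/2^s\rfloor:\ (j,i)\notin E,\ x_j+u_i=y\big\}.$$
We compute $v_s$ for $s=\log_2\Omega,\dots,0$. At the first level, each entry is $0$ or $-\infty$. At later levels, each finite entry satisfies $v_s(y)\in2v_{s+1}(y)+\{0,1,2\}$. So for each $y$ we need only test at most three candidates $c\in[0,\Omega)$.

A pair $(j,i)$ has position $y$ and rounded value $c$ exactly when
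$$\big(\Omega x_j+\lfloor a_j/2^s\rfloor\big)+\big(\Omega u_i+\lfloor b_i/2^s\rfloor\big)=\Omega y+c.$$
One call to Lemma 6 counts these pairs for all candidates $(y,c)$. One pass over $E$ subtracts the forbidden pairs. Then $v_s(y)$ is the largest candidate with a positive count, or $-\infty$ if there is none. There are $O(\log U)$ levels. ∎

## 5. Proof of Theorem 1

Fix $k\ge1$, and set
$$L=\lceil t^{1/k}\rceil,\qquad d=2k,\qquad \ell=20k,\qquad \varepsilon=2^{-50k}.$$
We may assume that $L$ is large enough for Theorem 5. Otherwise $t$ is bounded by a constant, and Bellman's algorithm suffices. With $M$ and $\rho$ as in that theorem,
$$M\le L^{1/4},\qquad \rho=O\big(t^{-1/(8k^24^k)}\big)=O(t^{-\varepsilon}),\qquad L^{-1/8}\le t^{-\varepsilon}.\tag{1}$$
Also $\eta=2^{-40k}/(640k)\ge\varepsilon$ and $t^{5/\ell}\le L^{1/4}$. A call to Lemma 7 therefore costs
$$\widetilde O\big(NKt^{-\varepsilon}+|E|+tL^{1/4}\big).\tag{2}$$

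Discard items of weight greater than $t$. Call an item *heavy* if its weight exceeds $t/L^2$, and *light* otherwise.

**Lemma 8.** *For any table $f$ and any set $I$ of at most $n$ heavy items, $f\oplus I$ can be computed w.h.p. in time $\widetilde O(nt^{1-\varepsilon}+t^{1+5/k})$.*

**Lemma 9.** *For any table $f$ and any set $I$ of at most $L$ light items, $f\oplus I$ can be computed w.h.p. in time $\widetilde O(Lt^{1-\varepsilon})$.*

Theorem 1 follows by applying Lemma 8 once and Lemma 9 to at most $\lceil n/L\rceil$ blocks. Both algorithms find a predecessor for each entry they create, so an optimal set can be recovered by backtracking.

### 5.1 Heavy items: proof of Lemma 8

Color the items independently and uniformly with $L^4$ colors. Start from $f'=f$. For each color class $Q$ in turn, replace $f'$ by the table
$$y\mapsto\max\Big\{f'(y),\ \max_{i\in Q}\big(f'(y-w_i)+p_i\big)\Big\}.$$
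Only the most profitable item of each weight in $Q$ matters, so we may assume $|Q|\le t$. The update is then one call to Lemma 7 with $E=\emptyset$. By (2), the total time is $\widetilde O(nt^{1-\varepsilon}+tL^{17/4})$, which is within the claimed bound.

Every finite value computed is attained by a subset of $I$. An optimal set for a given entry has fewer than $L^2$ items. With probability at least $1/2$ they receive distinct colors, and then the entry is computed correctly. Take the entrywise maximum over $O(\log U)$ independent runs. ∎

### 5.2 Light items: proof of Lemma 9

**Step 0: break ties.** Let $\Gamma$ be a sufficiently large constant power of $U$, and let $\Lambda=L\Gamma+1$. Replace $f$ by $\Lambda f$ and each $p_i$ by $\Lambda p_i+r_i$, where the $r_i$ are independent and uniform in $\{1,\dots,\Gamma\}$. At the end, we recover the original values by dividing by $\Lambda$ and rounding down.

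Apply the isolation lemma to the family of original maximizers of each entry. W.h.p., every finite entry $y$ of $f\oplus I$ now has a unique maximizer $S_y$. Uniqueness has two consequences.

- **(a)** $S_y$ is canonical.
- **(b)** For each $J\subseteq I$, the set $S_y\cap J$ is the unique maximizer of $f\oplus J$ at position $y-w(S_y\setminus J)$.

For (a), another set of the same weight and at least the same profit would also be a maximizer for $y$. For (b), if another set $Z\subseteq J$ were at least as good, then $Z\cup(S_y\setminus J)$ would be at least as good as $S_y$.

**Step 1: solve the block alone.** Since $w(I)\le t/L$, Bellman's algorithm finds the best subset of $I$ of each exact weight in total time $O(t)$. By also counting maximizers, with counts capped at two, we obtain the family $\mathcal F$ of canonical sets. It has $O(t/L)$ members, and we list them explicitly in time $O(t)$.

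**Step 2: cluster.** Greedily choose a maximal subfamily of $\mathcal F$ with pairwise distances greater than $\rho L$, and call its members *centers*. Since $w(I)\le t\le L^{d/2}$, Theorem 5 shows that there are fewer than $M$ centers. Assign to each $G\in\mathcal F$ a center $G^*$ with $|G\triangle G^*|\le\rho L$. This takes time $O(|\mathcal F|ML)=O(tM)$.

**Step 3: predict.** Form $R\subseteq I$ by including each item independently with probability $L^{-1/8}$. Let $h=\lceil cL^{1/8}\ln U\rceil$ for a large constant $c$. Two fixed sets at distance greater than $h$ agree on $R$ with probability at most $U^{-c}$. So w.h.p. $|R|=\widetilde O(L^{7/8})$ and
$$Z,Z'\in\mathcal F,\quad Z\cap R=Z'\cap R\quad\Longrightarrow\quad|Z\triangle Z'|\le h.\tag{3}$$
For each set of the form $Z\cap R$ with $Z\in\mathcal F$, choose one such $Z$ as its *guide*.

Compute $f\oplus R$ by Bellman's algorithm. For each finite entry $x$, backtrack to find a maximizer $S\subseteq R$. If $S$ has a guide $G$, create the *state* $(x,v,G)$ with $v=(f\oplus R)(x)$. Otherwise discard the entry. This step takes time $\widetilde O(tL^{7/8})$.

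**Step 4: follow the guides and correct them.** Color $I\setminus R$ independently and uniformly with $h^2$ colors. Process the color classes $Q$ in turn, as follows.

- Each state $(x,v,G)$ *proposes* the state $(x+w(X),\,v+p(X),\,G)$ for every $X\subseteq Q$ at distance at most one from $G\cap Q$.
- At each position in $\{0,\dots,t\}$ that receives a proposal, keep one proposal of maximum value. These replace the old states.

Run Step 4 independently $O(\log U)$ times, each time starting from the states of Step 3. At each position, output the largest final value, or $-\infty$ if there is none.

**Correctness.** Every state $(x,v,G)$ represents a set $S$ of processed items such that $v=f(x-w(S))+p(S)$ and $G$ is the guide of $S\cap R$. In particular, no output exceeds the true value.

Fix a finite entry $y$. By (a), $S_y\in\mathcal F$, so $S_y\cap R$ has a guide $G$. By (3), $|G\triangle S_y|\le h$. With probability at least $1/2$, a run of Step 4 gives distinct colors to the items of $G\triangle S_y$. Consider such a run.

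We claim that whenever $J$ is the set of items processed so far, the state at position $y-w(S_y\setminus J)$ represents $S_y\cap J$. For $J=R$ this follows from (b). Suppose it holds for $J$, and let $Q$ be the next class. That state has guide $G$, and $S_y\cap Q$ is at distance at most one from $G\cap Q$. So the state makes a proposal representing $S_y\cap(J\cup Q)$. By (b), this proposal is strictly better than any other set at the same position, so it is kept. This proves the claim.

Taking $J=I$ shows that the run computes entry $y$ correctly. W.h.p. every finite entry has such a run.

**Implementing Step 4.** Listing all proposals would take about $tL$ time, so we find the best ones without listing them.

After choosing the coloring, compute for every guide $G$ and class $Q$ the numbers $w(G\cap Q)$ and $p(G\cap Q)$, and the list
$$E(G,Q)=Q\cap(G\triangle G^*).$$
This takes time $O(|\mathcal F|(L+h^2))=\widetilde O(t)$. By the Chernoff bound, w.h.p. all these lists satisfy
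$$|E(G,Q)|=O(\rho L/h^2+\log U).\tag{4}$$

Now fix a class $Q$. A proposal takes $X=G\cap Q$, either unchanged or with one item $i\in Q$ flipped. We evaluate directly the unchanged proposals and those with $i\in E(G,Q)$.

For every other flip, $i\in G$ if and only if $i\in G^*$. Thus the center determines whether $i$ is added or removed. For each center $Z$, we make one call to Lemma 7 with the following input.

- **Sources:** $(x+w(G\cap Q),\ v+p(G\cap Q))$ for each state $(x,v,G)$ with $G^*=Z$.
- **Moves:** $(-w_i,-p_i)$ for $i\in Q\cap Z$, and $(w_i,p_i)$ for $i\in Q\setminus Z$.
- **Forbidden pairs:** a state with guide $G$, paired with any $i\in E(G,Q)$.

The allowed pairs are exactly the proposals not yet evaluated. Comparing the results of these calls with the directly evaluated proposals gives a best proposal at each position. Lemma 7 returns its source, and hence its guide.

**Running time.** There are at most $t+1$ states, and each belongs to one center. By (2) and (4), the class $Q$ costs
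$$\widetilde O\big(|Q|\,t^{1-\varepsilon}+t\rho L/h^2+MtL^{1/4}\big).$$
Summing over the $h^2=\widetilde O(L^{1/4})$ classes gives
$$\widetilde O\big(Lt^{1-\varepsilon}+\rho Lt+tL^{3/4}\big).$$
By (1), this and the cost of Steps 0–3 are all $\widetilde O(Lt^{1-\varepsilon})$. ∎

## 6. Proof of the counting lemma

The method of this section is due to Chan, Itakura, Ma and Yu [8]. They hash modulo a prime, write the residues in a large constant base, and extract selected coefficients by a trimmed inversion in the style of [4]. We adapt it to give exact counts, by counting modulo the prime and then listing and subtracting all false positives.

### 6.1 Parameters

Let $q=2^{\ell+3}$, and let $m$ be the least positive multiple of $q$ with $2^{\ell m}\ge t$. Put $V=q^m$ and $\sigma=e^{-2m/q^2}$. Then
$$2^m=\Theta(t^{1/\ell}),\qquad 8^mt\le V=O(8^mt),\qquad 2^{-m}\le\sigma\le t^{-\eta}.\tag{5}$$

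Identify each integer in $[0,V)$ with its vector of base-$q$ digits in the grid $\{0,\dots,q-1\}^m$. Write $|X|$ for the digit sum of $X$, and $X\preceq S$ for the coordinatewise order.

Call a vector *balanced* if each digit occurs in it exactly $m/q$ times. Balanced vectors have three properties.

- Their digit sum is $s=m(q-1)/2$.
- There are at least $V/(m+1)^q$ of them. Indeed, their number is the largest of at most $(m+1)^q$ multinomial coefficients that sum to $V$.
- For each balanced $S$, exactly $\tau=(q!)^{m/q}\ge V/e^m$ vectors $X$ satisfy $X\preceq S$.

Put $\kappa=V/\tau$, so that $1\le\kappa\le e^m$.

### 6.2 Selected coefficients

**Lemma 10.** *Let $F_1,\dots,F_g$ and $G_1,\dots,G_g$ be polynomials in $z_1,\dots,z_m$, with individual degrees less than $q$ and integer coefficients of absolute value $U^{O(1)}$. Let $\mathcal S$ be a set of $O(t)$ balanced vectors. The coefficients of $z^S$ in $F_iG_j$, for all $i,j$ and all $S\in\mathcal S$, can be computed in time $\widetilde O(gV+g^2\sigma V)$.*

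*Proof.* Let $\mathcal D=\{X:X\preceq S\text{ for some }S\in\mathcal S\}$. We first bound its size.

By Hoeffding's inequality, at most $\sigma V$ grid points have $|X|\le s-m$. Every other point of $\mathcal D$ has the form $S-X'$, where $S\in\mathcal S$, $X'$ is nonnegative, and $|X'|<m$. There are at most $\binom{2m}m\le4^m$ such $X'$. By (5),
$$|\mathcal D|\le\sigma V+O(4^mt)=O(\sigma V).$$
We list $\mathcal D$ by searching downward from $\mathcal S$.

Next, split each input polynomial into its $O(mq)$ homogeneous components. Evaluate each component on the whole grid, one variable at a time, in $O(mqV)$ operations. This takes total time $\widetilde O(gV)$.

Fix $i,j$, and let $H$ be the homogeneous component of degree $s$ of $F_iG_j$. Each value $H(X)$ is a sum of $s+1$ products of stored values. Define the mixed finite difference
$$\widehat H(S)=\sum_{X\preceq S}H(X)\prod_{r=1}^m(-1)^{S_r-X_r}\binom{S_r}{X_r}.$$
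This transform is a composition of $m$ one-dimensional transforms. Each computes its value at a point from at most $q$ points at or below it. As $\mathcal D$ is downward closed, we can compute $\widehat H$ on $\mathcal D$ from $H$ on $\mathcal D$ in $O(mq|\mathcal D|)$ operations.

Let $S$ be balanced. A monomial $z^{S'}$ of degree $s$ with $S'\ne S$ has $S'_r<S_r$ for some $r$. The difference of order $S_r$ in $z_r$ annihilates it. The monomial $z^S$ contributes $\prod_rS_r!$. Hence the desired coefficient is $\widehat H(S)/\prod_rS_r!$. Each pair $i,j$ takes time $\widetilde O(\sigma V)$. ∎

### 6.3 Proof of Lemma 6

Regard $A$ and $B$ as nonempty sets with positive multiplicities $\mu(a)$ and $\nu(b)$. In the bounds below, $|A|$ and $|B|$ denote the original sizes. We give an algorithm that is correct for each fixed $y$ with probability at least $3/4$. Taking the most frequent answer over $O(\log U)$ runs then proves the lemma.

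**Counting modulo a prime.** Choose a uniformly random prime $P\in[V,2V]$. There are $\Omega(V/\log V)$ such primes. So a fixed nonzero integer of absolute value $U^{O(1)}$ is divisible by $P$ with probability at most $\theta/V$, for some $\theta=O(\log U)$.

Remove every element of $A$ that is congruent modulo $P$ to another element of $A$, and do the same for $B$. Count all pairs involving a removed element by enumeration. The expected number of these pairs is
$$O(|A||B|\,t\theta/V)=\widetilde O(\sigma|A||B|).$$
Abort the run if their number exceeds $16$ times this bound, which happens with probability at most $1/16$. From now on, $A$ and $B$ each inject into $\mathbb Z_P$.

By FFT, compute in time $\widetilde O(V)$ the sum of $\mu(a)\nu(b)$ over all pairs with $a+b\equiv y\pmod P$, for every $y$. Call such a pair *false for $y$* if $a+b\ne y$. It remains to list the false pairs and subtract their contributions.

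Call $y$ *good* if it has at most
$$\Phi=8\theta|A||B|/V$$
false pairs. By Markov's inequality, each $y$ is good with probability at least $7/8$. We show that w.h.p. all false pairs of all good $y$ are found.

**One round.** Let $g=\lceil2\sqrt{\Phi/\kappa}\rceil$. Assign the elements of $A$ independently and uniformly to groups $A_1,\dots,A_g$, and those of $B$ to groups $B_1,\dots,B_g$. Choose independent uniform $\lambda\in\mathbb Z_P\setminus\{0\}$ and $u,u'\in\mathbb Z_P$. Define the following residues in $[0,P)$:
$$\alpha(a)=\lambda a+u,\qquad\beta(b)=\lambda b+u',\qquad\gamma(y)=\lambda y+u+u'.$$

Consider each $y$ for which $\gamma(y)$ is less than $V$ and balanced. The *bucket* $(y,i,j)$ consists of the pairs $(a,b)\in A_i\times B_j$ such that $\alpha(a),\beta(b)<V$ and their digit vectors add coordinatewise to that of $\gamma(y)$. Every pair in this bucket satisfies $a+b\equiv y\pmod P$.

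For each bucket and for $e=0,1$, compute
$$N_e=\sum_{(a,b)\text{ in the bucket}}\mu(a)\nu(b)\,(a+b-y)^2\,b^e.$$
Expanding the square expresses $N_e$ as a linear combination of the coefficients of $z^{\gamma(y)}$ in the products
$$\Bigg(\sum_{a\in A_i,\ \alpha(a)<V}\mu(a)\,a^{e_1}z^{\alpha(a)}\Bigg)\Bigg(\sum_{b\in B_j,\ \beta(b)<V}\nu(b)\,b^{e_2}z^{\beta(b)}\Bigg),$$
where $0\le e_1\le2$ and $0\le e_2\le3$. So $O(1)$ calls to Lemma 10 give these sums for all buckets.

If $N_0\ne0$, put $b=N_1/N_0$. If $b\in B$, look up an $a\in A$ with $a\equiv y-b\pmod P$, and record $(a,b)$ if it is false for $y$. Pairs with $a+b=y$ contribute zero to $N_0$ and $N_1$. Thus a false pair is recorded whenever it is the only false pair in its bucket.

**Probability of finding a pair.** Fix a good $y$ and a false pair $(a,b)$ for it. The pair $(\alpha(a),\beta(b))$ is uniform in $\mathbb Z_P^2$ and independent of $\lambda$. With probability at least
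$$\frac V{(m+1)^q}\cdot\frac\tau{P^2}\ge\frac1{4\kappa(m+1)^q},$$
both residues are less than $V$ and their digit vectors add to a balanced vector. That vector is then $\gamma(y)$, so $(a,b)$ lies in a bucket of $y$. Condition on any such values of $\alpha(a)$ and $\beta(b)$.

Let $(a',b')$ be another false pair for $y$. Since $A$ and $B$ inject into $\mathbb Z_P$, we have $a'\not\equiv a$ and $b'\not\equiv b$. Hence $\beta(b')\equiv\beta(b)+\lambda(b'-b)$ is uniform among the residues other than $\beta(b)$. The probability that $\beta(b')<V$ and $\beta(b')\preceq\gamma(y)$ is therefore $(\tau-1)/(P-1)\le1/\kappa$. Independently, $a'$ and $b'$ fall in the groups of $a$ and $b$ with probability $g^{-2}$.

So the bucket contains another false pair with probability at most $\Phi/(\kappa g^2)\le1/4$. A round thus records $(a,b)$ with probability $\Omega(1/(\kappa(m+1)^q))$. Since $q$ is constant and $m=O(\log U)$, w.h.p. $\widetilde O(\kappa)$ independent rounds record all false pairs of all good $y$. For each $y$, we subtract $\mu(a)\nu(b)$ once for each distinct recorded pair.

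**Running time.** The rounds take time $\widetilde O(\kappa gV+\kappa g^2\sigma V)$. We have $g\le g^2\sigma+1/\sigma$ and $\kappa g^2=O(\Phi+\kappa)$. The total time is therefore
$$\widetilde O(\Phi\sigma V+\kappa V/\sigma)=\widetilde O\big(\sigma|A||B|+32^mt\big),$$
where we used $\kappa\le e^m$, $V=O(8^mt)$ and $8e^{1+2/q^2}<32$. By (5), this is $\widetilde O(|A||B|t^{-\eta}+t^{1+5/\ell})$. ∎

## 7. Proofs of the corollaries

**Corollary 2, part 1.** If $t\ge\sqrt n$, apply Theorem 1 with $\delta=1/(2C)$. Then $nt^{1-\varepsilon}\le n^{1-\varepsilon/2}t$ and $t^{1+\delta}\le\sqrt n\,t$.

If $t<\sqrt n$, keep only the $\lfloor t/w\rfloor$ most profitable items of each weight $w$. This leaves $\widetilde O(t)$ items, and Bellman's algorithm takes time $\widetilde O(t^2)=\widetilde O(n)$.

For Bounded and Unbounded Knapsack, cap each multiplicity at $t$. Binary splitting then replaces each item type by $O(\log t)$ ordinary items. ∎

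**Corollary 2, part 2.** We use the random ordering of He and Xu [11]. Assume that all profits are positive and that the items do not all fit. A fixed optimal set $S$ then has weight in $(t-w_{\max},t]$.

Order the items uniformly at random. By Hoeffding's inequality for sampling without replacement [12], w.h.p. the weight of $S$ among the first $j$ items is within $O(w_{\max}\sqrt{n\log U})$ of $jt/n$, for all $j$.

Split the order into $O(\sqrt n)$ consecutive groups of at most $\lceil\sqrt n\rceil$ items. While one group is processed, the prefix weight of $S$ stays in a known interval of length $T=\Theta(w_{\max}\sqrt{n\log U})$. Restrict the current table to that interval, shift its indices, and apply Theorem 1 in its form for arbitrary tables. All finite entries are attained by actual sets, and the entry at the prefix weight of $S$ is at least the prefix profit of $S$. So the best final entry of weight at most $t$ is optimal.

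The total time is $\widetilde O(nT^{1-\varepsilon}+\sqrt n\,T^{1+\delta})$. Take $\delta=1/(4C+4)$. Then $T^\delta=\widetilde O(n^{1/4})$ and $T^{-\varepsilon}=O(n^{-\varepsilon/2})$, which gives the claim. ∎

**Corollary 3, part 1.** Discard items with nonpositive profit or weight above $t$. The greedy 2-approximation gives a number $T'$ with $\mathrm{OPT}\le T'\le2\,\mathrm{OPT}$. Apply the algorithm with table length $T'$, weights $p_i$ and profits $-w_i$. It finds the minimum weight needed for each exact profit, and this determines the optimum. ∎

**Corollary 3, part 2.** Items with zero weight vector can be decided in advance. Encode the other nonnegative weight vectors in mixed radix, with radices $2t_j+1$. Let $t=O(T)$ be the code of $(t_1,\dots,t_r)$. Adding the codes of two feasible vectors causes no carry.

Discard infeasible items. Call an item heavy if its $j$-th weight exceeds $t_j/L^2$ for some $j$. A feasible set has fewer than $rL^2$ heavy items, so the proof of Lemma 8 applies with $r^2L^4$ colors. Every other item has code at most $t/L^2$, and any $L$ such items together form a feasible vector. So Lemma 9 applies to blocks of these items.

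After each color class of heavy items and each block of light items, erase the entries that encode infeasible vectors. Then no carry ever occurs, and the running time is that of Theorem 1. ∎

## 8. Open questions

Can Knapsack be solved in time $\widetilde O(n+n^{1-\varepsilon}t)$ for an absolute constant $\varepsilon>0$? In our proof, the savings from both Theorem 5 and Lemma 6 deteriorate as $\log t/\log n$ grows. We also leave open whether $n$ can be replaced by the number $D$ of distinct weights in the first term of Theorem 1, apart from the time to read the input.
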